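# Calderón–Zygmund operators on UMD spaces: Dini kernels and the optimal constant

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every Calderón–Zygmund operator with a Dini kernel is bounded on $L^p(\mathbb R^d;X)$ for every UMD space $X$. This removes the logarithmic smoothness assumption from Figiel's theorem. We also determine the dependence on $X$: the symmetric part of the operator is bounded linearly by the UMD constant, and the antisymmetric part linearly by the Hilbert transform constant. Both results follow from one inequality for convex functions, proved by developing Treil's Bellman function transference.

## 1. Introduction

Let $1<p<\infty$ and let $X$ be a Banach space. Write $\beta=\beta_{p,X}$ for the best constant in
$$\Big\|\sum\pm df_n\Big\|_{L^p(X)}\le\beta\Big\|\sum df_n\Big\|_{L^p(X)}$$
for martingale differences $df_n$. Write $\hbar=\hbar_{p,X}$ for the norm of the Hilbert transform on $L^p(\mathbb R;X)$, which equals its norm on $L^p(\mathbb T;X)$ [HNVW, Chapter 5]. The space $X$ is UMD if $\beta<\infty$. Burkholder [Bu] and Bourgain [Bo] proved $\hbar\lesssim\beta^2$ and $\beta\lesssim\hbar^2$.

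We use the maximum norm on $\mathbb R^d$. Cubes are half-open and axis-parallel, and $\langle f\rangle_Q$ is the average of $f$ over $Q$. Unless stated otherwise, implicit constants depend only on $d$.

A *Dini Calderón–Zygmund operator* is a bounded operator $T$ on $L^2(\mathbb R^d)$ such that
$$\langle Tf,g\rangle=\iint K(x,y)f(y)g(x)\,dy\,dx$$
for bounded $f,g$ with disjoint compact supports. The kernel must satisfy $|K(x,y)|\le C_K|x-y|^{-d}$ and
$$|K(x,y)-K(x',y)|+|K(y,x)-K(y,x')|\le\omega\Big(\frac{|x-x'|}{|x-y|}\Big)|x-y|^{-d}$$
for $|x-x'|\le\frac12|x-y|$. Here $\omega$ is nondecreasing and $\|\omega\|_{\rm Dini}=\int_0^1\omega(t)\,dt/t<\infty$.

Pairings are bilinear, $T^t$ is the transpose, and $T_\pm=\frac12(T\pm T^t)$. Put
$$\tau=\sup_Q\frac1{|Q|}\int_Q\big(|T1_Q|+|T^t1_Q|\big),\qquad [T]=\tau+C_K+\|\omega\|_{\rm Dini}.$$
Note that $\tau\le2\|T\|_{L^2\to L^2}$.

### Previous results

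There are two basic questions about $T$ on $L^p(\mathbb R^d;X)$. To my knowledge, the best available answers were as follows.

**How much smoothness is needed?** Figiel's theorem [F], in the form given by Airta, Martikainen and Vuorinen [AMV], treats a UMD space of type $r$ and cotype $q$ under the condition
$$\int_0^1\omega(t)\Big(1+\log\frac1t\Big)^{\alpha}\frac{dt}t<\infty,\qquad\alpha=\frac1{\min(r,q')}\ge\frac12 .$$
Li [L] recently proved the scalar $T(1)$ theorem with $\alpha=0$, using orthogonality in $L^2$. For general UMD spaces the case $\alpha=0$ remained open.

**How does the norm depend on $X$?** For Hölder kernels the general bound is $O(\beta^2)$; see Hänninen and Hytönen [HH]. Linear bounds were known in special cases.

- Geiss, Montgomery-Smith and Saksman [GMS] obtained $O(\beta)$ for even, and $O(\hbar)$ for odd, smooth Fourier multipliers homogeneous of degree zero.
- Pott and Stoica [PS] obtained $O(\beta)$ for symmetric operators when $d=1$, $T1=T^t1=0$ and $\omega(t)=Ct^\delta$ with $\delta>\frac12$.
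- Domelevo and Petermichl [DP] found a particular dyadic shift whose norm is comparable to $\hbar$.

Lorist and van Neerven [LN] recently constructed spaces with $\hbar\approx\beta^2$ and spaces with $\beta\approx\hbar^2$, with arbitrarily large constants. Hence neither constant alone gives a linear bound for all operators. This leaves open what the correct bound is.

### New results

We answer both questions.

**Theorem A.** *Let $T$ be a Dini Calderón–Zygmund operator on $\mathbb R^d$, let $X$ be a UMD space over the same scalar field, and let $1<p<\infty$. Then, on $L^p(\mathbb R^d;X)$,*
$$\|T_+\|\le C_d[T]\,\beta_{p,X},\qquad\|T_-\|\le C_d[T]\,\hbar_{p,X}.$$
*In particular,*
$$\|T\|\le C_d[T]\,(\beta_{p,X}+\hbar_{p,X}).$$

No cancellation condition such as $T1=0$ is assumed, and $C_d$ does not depend on $p$. For $d\ge2$, all three bounds are optimal up to $C_d$ for **every** $X$ and $p$. The Dini condition cannot be weakened in an estimate of this form. Both optimality statements are proved in Section 5.

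On the spaces $Y_n$ of [LN], at $p=2$, the earlier general bound has order $n^2$. Theorem A gives order $n$, and order $\sqrt n$ for antisymmetric operators.

Two consequences are immediate.

- Together with Li's scalar theorem, Theorem A gives the UMD-valued $T(1)$ theorem for Dini kernels: weak boundedness and $T1,T^t1\in\mathrm{BMO}$ imply boundedness on $L^p(\mathbb R^d;X)$.
- A Fourier multiplier with $|\partial^\gamma m(\xi)|\le|\xi|^{-|\gamma|}$ for all derivatives of order at most $d+2$ has a standard kernel. Its norm is therefore $O(\beta+\hbar)$. It is $O(\beta)$ if $m$ is even and $O(\hbar)$ if $m$ is odd.

We deduce Theorem A from a statement about convex functions. Let $Z$ be a real vector space and $B$ a real bilinear form on $Z$. Write
$$\delta_u^2\Phi(a)=\Phi(a+u)+\Phi(a-u)-2\Phi(a).$$
We say that $\Phi:Z\to[0,\infty)$ *dominates* $B$ if $\Phi$ is convex, $\Phi(0)=0$, and
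$$|B(u,v)|\le\delta_u^2\Phi(a)+\delta_v^2\Phi(a)\qquad(a,u,v\in Z).\tag{1}$$

**Theorem B.** *Let $Z$ be finite-dimensional and let $\Phi$ dominate $B$. For every real Dini Calderón–Zygmund operator $T$ and every $z\in C_c(\mathbb R^d;Z)$,*
$$\Big|\int B(Tz(x),z(x))\,dx\Big|\le C_d[T]\int\Phi(z(x))\,dx .$$

### Method

The starting point is Treil's idea [T]. He takes the Bellman function of the simplest martingale transform as a black box. He then replaces a long block of a martingale by one step to reweighted averages of its endpoints, followed by a return to those endpoints. One Jensen gap thus pays for the whole block, and operators of complexity $k$ cost only $O(k)$.

Pott and Stoica brought this idea to UMD spaces, with an exponential loss in $k$. Lemma 1 removes the loss by using a separate step for each pair of endpoints. Lemmas 2 and 3 show that the same Jensen gap also pays for paraproducts. The linear cost then gives exactly the Dini condition when complexities are grouped as $k=2^m$, a grouping used in [HRT] and [L].

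We also use telescoping over scales as in [F, BCR], and random translations of the dyadic grid as in [NTV].

We need one classical martingale result, Fefferman's inequality combined with the John–Nirenberg theorem [G]. Let $L=\sum_n l_n$ be a finite sum of real, mean-zero dyadic martingale differences on a cube $Q$. For $b\in L^2(Q)$,
$$\Big|\int_QLb\Big|\lesssim\|b\|_{\mathrm{BMO}(Q)}\int_Q\Big(\sum_n l_n^2\Big)^{1/2},\tag{2}$$
where $\|b\|_{\mathrm{BMO}(Q)}=\sup_I\langle|b-\langle b\rangle_I|\rangle_I$ over dyadic subcubes $I\subseteq Q$. Taking $b=\operatorname{sgn}L$ gives
$$\int_Q|L|\lesssim\int_Q\Big(\sum_n l_n^2\Big)^{1/2}.\tag{3}$$

## 2. Three lemmas on convex functions

In this section $Z$ is finite-dimensional and $D$ dominates $B$. Then $D$ also dominates the transposed form $(u,v)\mapsto B(v,u)$.

For $a\in Z$, choose a subgradient $\ell_a$ of $D$ at $a$ and put
$$D_a(u)=D(a+u)-D(a)-\ell_a(u).$$
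The function $D_a$ again dominates $B$.

**Lemma 1.** *For all $u,v\in Z$, we have $|B(u,v)|\le12\,(D(u)+D(v))$.*

*Proof.* Apply (1) at $(u+v)/3$ with increments $u/3$ and $v/3$. Since $D\ge0$,
$$\tfrac19|B(u,v)|\le D\big(\tfrac{2u+v}3\big)+D\big(\tfrac v3\big)+D\big(\tfrac{u+2v}3\big)+D\big(\tfrac u3\big).$$
The four points are convex combinations of $0,u,v$. By convexity, the right side is at most $\frac43(D(u)+D(v))$. ∎

For the next two lemmas, let $w_0,\dots,w_k$ be a $Z$-valued dyadic martingale on a cube $Q$. Thus $w_n$ equals $w_I:=\langle w_k\rangle_I$ on each subcube $I$ of generation $n$. We do not assume $w_0=0$.

In general $\int\max_nD(w_n)$ is not controlled by $\int D(w_k)$, because Doob's inequality fails in $L^1$. We use instead the nonnegative function
$$G(a)=2D(a/2)-4D(a/4).$$

**Lemma 2.** $\displaystyle\int_Q\max_{n\le k}G(w_n)\le12\int_QD(w_k)$.

*Proof.* The function $\Psi(a,s)=sD(a/s)$ is jointly convex on $Z\times(0,\infty)$. It is nonincreasing in $s$, because $D$ is convex and $D(0)=0$. Moreover, $G=\Psi(\cdot,2)-\Psi(\cdot,4)$.

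Construct a family $\mathcal S$ of stopping cubes of generation at most $k$, starting with $Q$. The stopping children $S'$ of $S\in\mathcal S$ are the maximal dyadic cubes $S'\subsetneq S$ with $G(w_{S'})>6G(w_S)$. The sets $E_S=S\setminus\bigcup S'$ partition $Q$, and
$$\int_Q\max_nG(w_n)\le6A,\qquad A:=\sum_{S\in\mathcal S}|S|G(w_S).$$

Put
$$R_S=\sum_{S'}|S'|\Psi(w_{S'},4)+\int_{E_S}D(w_k)-|S|\Psi(w_S,4).$$
Consider the function on $S$ equal to $(w_{S'},4)$ on each $S'$ and to $(w_k,1)$ on $E_S$. Its average is $(w_S,1+3\rho)$, where $\rho=\sum_{S'}|S'|/|S|$. Jensen's inequality gives
$$R_S\ge|S|\big(\Psi(w_S,1+3\rho)-\Psi(w_S,4)\big)\ge0 .$$

If $\rho\le\frac13$, this yields $|S|G(w_S)\le R_S$. If $\rho>\frac13$, the stopping rule yields $|S|G(w_S)\le\frac12\sum_{S'}|S'|G(w_{S'})$. Summing over $S$, we obtain
$$A\le\sum_SR_S+\tfrac12A.$$
The sum of the $R_S$ telescopes to $\int_QD(w_k)-|Q|\Psi(w_Q,4)$. Hence $A\le2\int_QD(w_k)$. ∎

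**Lemma 3.** $\displaystyle\int_Q\Big(\sum_{n=0}^{k-1}|B(w_n,w_{n+1}-w_n)|^2\Big)^{1/2}\lesssim\int_QD(w_k)$.

*Proof.* Let $E_n$ denote averaging over the cubes of generation $n$. Define the nonnegative functions
$$\sigma_n(\lambda)=E_nD(\lambda w_{n+1})-D(\lambda w_n),\qquad\sigma_n=\int_{3/16}^{5/16}\sigma_n(\lambda)\,d\lambda .$$
Telescoping, and the bound $0\le D(\lambda a)\le D(a)$ for $0\le\lambda\le1$, give
$$\int_Q\sum_n\sigma_n\le\int_QD(w_k).\tag{4}$$

Fix a cube $I$ of generation $n$. On $I$ write $a=w_I$ and $h=w_{n+1}-w_n$, and put $\varphi(\lambda)=D(\lambda a)$. Let $0<t\le\frac1{16}$ and $\frac3{16}\le\lambda\le\frac5{16}$. Then
$$D_{\lambda a}(ta)\le D_{\lambda a}(ta)+D_{\lambda a}(-ta)=\delta_t^2\varphi(\lambda).$$
The function $D_{\lambda a}(\lambda h)$ is nonnegative, is constant on the $2^d$ children of $I$, and has average $\sigma_n(\lambda)$. It is therefore at most $2^d\sigma_n(\lambda)$. Lemma 1, applied to $D_{\lambda a}$, now gives
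$$t\lambda|B(a,h)|\le12\big(\delta_t^2\varphi(\lambda)+2^d\sigma_n(\lambda)\big).\tag{5}$$

Let $\nu=\varphi''$, a positive measure. We have $\delta_t^2\varphi(\lambda)=\int(t-|s-\lambda|)_+\,d\nu(s)$ for all $t>0$ and all $\lambda$. Since $\varphi(0)=0$,
$$G(a)=2\delta_{1/4}^2\varphi(\tfrac14)\ge\tfrac14\nu\big([\tfrac18,\tfrac38]\big).$$
For $t\le\frac1{16}$ it follows that
$$\int_{3/16}^{5/16}\delta_t^2\varphi(\lambda)\,d\lambda\le t^2\nu\big([\tfrac18,\tfrac38]\big)\le4t^2G(a).$$
Integrating (5) in $\lambda$ gives $|B(a,h)|\lesssim tG(a)+\sigma_n/t$. Taking the infimum over $0<t\le\frac1{16}$,
$$|B(a,h)|\lesssim\big(G(a)\sigma_n\big)^{1/2}+\sigma_n .$$
Consequently,
$$\Big(\sum_n|B(w_n,w_{n+1}-w_n)|^2\Big)^{1/2}\lesssim\max_nG(w_n)+\sum_n\sigma_n .$$
Lemma 2 and (4) finish the proof. ∎

## 3. Proof of Theorem B

Write $\Lambda(u)=\int B(Tu,u)$. This is a continuous quadratic form on $L^2(\mathbb R^d;Z)$.

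Fix integers $M<N$ with $2^{-M}>\operatorname{diam}\operatorname{supp}z$. For $\eta\in[0,2^{-M})^d$ and $n\ge M$, let
$$\mathcal D_n=\{\eta+2^{-n}(m+[0,1)^d):m\in\mathbb Z^d\}.$$
Let $z_n$ be the conditional expectation of $z$ with respect to $\mathcal D_n$, and let $\Delta_n=z_{n+1}-z_n$. The translation $\eta$ stays fixed until Step 5.

Define
$$K_n(x,y)=\frac{\langle T1_J,1_I\rangle}{|I||J|}\qquad(x\in I,\ y\in J,\ I,J\in\mathcal D_n).$$
These functions form a martingale for the partitions $\mathcal D_n\times\mathcal D_n$, and
$$\Lambda(z_n)=\iint K_n(x,y)B(z_n(y),z_n(x))\,dx\,dy .$$

If a bounded set $E$ is disjoint from a cube $I$, then $|T1_E(x)|\le C_K\int_E|x-y|^{-d}dy$ for almost every $x\in I$. Also,
$$\int_I\int_{3I\setminus I}|x-y|^{-d}\,dy\,dx\lesssim|I|.\tag{6}$$
Using these facts for $I\ne J$, and the definition of $\tau$ for $I=J$, we get
$$|K_n|\lesssim[T]\,2^{nd}.\tag{7}$$

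### Step 1. An identity

Put
$$\begin{aligned}h_n(x,y)={}&B(z_{n+1}(y),z_{n+1}(x))-B(z_n(y),z_n(x))\\&-B(z_n(x),\Delta_n(x))-B(\Delta_n(y),z_n(y)),\end{aligned}$$
and $F_j^k=\sum_{n=j}^{j+k-1}h_n$. Bilinearity gives two properties.

(a) The function $h_n$ is constant on the cells of $\mathcal D_{n+1}\times\mathcal D_{n+1}$ and has mean zero on the cells of $\mathcal D_n\times\mathcal D_n$.

(b) The function $h_n$ does not change when a constant vector is added to $z$.

Set
$$L=\sum_{n=M}^{N-1}B(z_n,\Delta_n),\qquad L'=\sum_{n=M}^{N-1}B(\Delta_n,z_n).$$
Then
$$B(z_N(y),z_N(x))=B(z_M(y),z_M(x))+L(x)+L'(y)+\sum_{n=M}^{N-1}h_n(x,y).\tag{8}$$

The sets $U_n=\bigcup_{I\in\mathcal D_n}I\times3I$ are symmetric and decrease with $n$. The set $W_j=U_{j-1}\setminus U_j$ is a disjoint union of boxes $P\times R$ with
$$P,R\in\mathcal D_j,\qquad\operatorname{dist}(P,R)\ge2^{-j},\qquad R\subset7P.$$
For each $n\ge M$, the set $U_M$ is the disjoint union of $U_n$ and the $W_j$ with $M<j\le n$.

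By the choice of $M$, any two cubes of $\mathcal D_M$ meeting $\operatorname{supp}z$ are equal or adjacent. So $B(z_n(y),z_n(x))$ vanishes outside $U_M$ for all $n\ge M$. Multiply (8) by $K_N$ and integrate over $U_M$. The result is
$$\begin{aligned}\Lambda(z_N)-\Lambda(z_M)={}&\sum_{Q\in\mathcal D_M}\int_Q\big(L\,T1_{3Q}+L'\,T^t1_{3Q}\big)\\&+\sum_{j=M}^{N-1}\iint_{U_j}K_{j+1}F_j^1+\sum_{j=M+1}^{N-1}\iint_{W_j}K_NF_j^{N-j}.\end{aligned}\tag{9}$$
Only finitely many cubes contribute to these sums.

### Step 2. The first sum

Let $Q\in\mathcal D_M$, and let $I\subseteq Q$ be a dyadic cube with centre $x_I$ and side $\ell$. Split
$$T1_{3Q}=T1_I+T1_{3I\setminus I}+T1_{3Q\setminus3I}.$$
By the definition of $\tau$ and by (6), the first two terms have $L^1(I)$ norm $\lesssim[T]|I|$. On $I$, the third differs from a constant by at most
$$\int_{|y-x_I|\ge3\ell/2}\omega\Big(\frac{\ell}{2|y-x_I|}\Big)\frac{dy}{|y-x_I|^d}\lesssim\|\omega\|_{\rm Dini}.$$
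Thus $\|T1_{3Q}\|_{\mathrm{BMO}(Q)}\lesssim[T]$, and likewise for $T^t$.

Apply (2) and Lemma 3 with $D=\Phi$, to $B$ and to its transpose. By Jensen's inequality, the absolute value of the first sum in (9) is
$$\lesssim[T]\int\Phi(z_N)\le[T]\int\Phi(z).\tag{10}$$

### Step 3. One Jensen gap controls a block

For $P=x_P+2^{-j}[0,1)^d\in\mathcal D_j$, let $P^*=x_P+2^{-j}[-3,5)^d$. This cube contains $7P$ and is a union of $8^d$ cubes of $\mathcal D_j$. For $k\ge0$ define
$$\Gamma_k(P)=\int_{P^*}\Phi(z_{j+k})-|P^*|\,\Phi(\langle z\rangle_{P^*}).$$
By Jensen's inequality, $\Gamma_k(P)$ is nonnegative and nondecreasing in $k$.

We claim that, uniformly in $k\ge1$,
$$\iint_{P\times R}|F_j^k|\lesssim|P|\,\Gamma_k(P)\qquad(P,R\in\mathcal D_j,\ R\subset P^*).\tag{11}$$

To prove this, put $c=\langle z\rangle_{P^*}$ and $w_n=z_{j+n}-c$. Let $D=\Phi_c$, in the notation of Section 2. The linear term in $D$ integrates to zero, so
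$$\int_{P^*}D(w_n)=\Gamma_n(P).$$
By (b),
$$\begin{aligned}F_j^k(x,y)={}&B(w_k(y),w_k(x))-B(w_0(y),w_0(x))\\&-\sum_{n<k}B(w_n,w_{n+1}-w_n)(x)-\sum_{n<k}B(w_{n+1}-w_n,w_n)(y).\end{aligned}$$
By Lemma 1, each of the first two terms has $L^1(P\times R)$ norm at most $24|P|\Gamma_k(P)$. For the third term use (3) and Lemma 3 on $P$. For the fourth use them on $R$, with the transposed form. Since $D\ge0$, the integrals of $D(w_k)$ over $P$ and over $R$ are at most $\Gamma_k(P)$. This proves (11).

### Step 4. The other two sums

By (7) and (11), each box $P\times R\subset U_j$ with $P,R\in\mathcal D_j$ satisfies
$$\Big|\iint_{P\times R}K_{j+1}F_j^1\Big|\lesssim[T]\,\Gamma_1(P).$$

Now let $P\times R$ be a box of $W_j$. On this box, $K_n$ is the conditional expectation of $K$ for $n\ge j$. The smoothness of $K$ gives
$$|K_n-K_{j+k}|\le2\omega(2^{-k})\,|P|^{-1}\qquad(k\ge1,\ n\ge j+k).\tag{12}$$
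Put $k_m=\min(2^m,N-j)$ for $m\ge0$. By (a),
$$\iint_{P\times R}K_{j+k_m}\big(F_j^{k_{m+1}}-F_j^{k_m}\big)=0.$$
Telescoping therefore gives
$$\iint_{P\times R}K_NF_j^{N-j}=\iint_{P\times R}K_{j+1}F_j^1+\sum_{m\ge0}\iint_{P\times R}\big(K_{j+k_{m+1}}-K_{j+k_m}\big)F_j^{k_{m+1}}.$$
The terms with $2^m\ge N-j$ vanish. In the others, $k_m=2^m$ and $k_{m+1}\le2^{m+1}$. We estimate the right side by (7), (11) and (12).

Each $P$ occurs with at most $7^d$ cubes $R$. Write
$$\mathcal G_k=\sum_{j=M}^{N-1}\sum_{P\in\mathcal D_j}\Gamma_k(P).$$
Combining these estimates with (9) and (10), we obtain
$$|\Lambda(z_N)-\Lambda(z_M)|\lesssim[T]\int\Phi(z)+[T]\,\mathcal G_1+\sum_{m\ge0}\omega(2^{-2^m})\,\mathcal G_{2^{m+1}}.\tag{13}$$

### Step 5. Averaging

Let $\eta$ be uniformly distributed on $[0,2^{-M})^d$. For $n\in\mathbb Z$ put
$$e_n=\int_{\mathbb R^d}\Phi\big(\langle z\rangle_{x+[0,2^{-n})^d}\big)\,dx .$$
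Jensen's inequality gives $0\le e_n\le\int\Phi(z)$.

For $n\ge M$, the translation $\eta$ is uniform modulo $2^{-n}\mathbb Z^d$. The cubes $P^*$ with $P\in\mathcal D_j$ have side $2^{-(j-3)}$ and cover each point exactly $8^d$ times. Hence
$$\mathbb E\sum_{P\in\mathcal D_j}\Gamma_k(P)=8^d(e_{j+k}-e_{j-3}).$$
Summing over $j$,
$$\mathbb E\,\mathcal G_k=8^d\sum_{i=-3}^{k-1}(e_{N+i}-e_{M+i})\le8^d(k+3)\int\Phi(z).$$
Since $\omega$ is nondecreasing,
$$\sum_{m\ge0}2^m\omega(2^{-2^m})\le2\sum_{k\ge1}\omega(2^{-k})\le\frac2{\log2}\|\omega\|_{\rm Dini}.$$
Thus (13) yields
$$\mathbb E|\Lambda(z_N)-\Lambda(z_M)|\lesssim[T]\int\Phi(z).$$

Finally, $z_N\to z$ in $L^2$ as $N\to\infty$, by uniform continuity. Also $\|z_M\|_2\le2^{Md/2}\|z\|_1\to0$ as $M\to-\infty$. Both limits are uniform in $\eta$, so Theorem B follows. ∎

## 4. The Bellman functions and Theorem A

Let $X$ be a real UMD space and let $Z=X\times X^*$. For $u=(x,x^*)$ and $v=(y,y^*)$, define
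$$B_\pm(u,v)=\tfrac12\big(\langle x,y^*\rangle\pm\langle y,x^*\rangle\big),\qquad V(u)=\frac{\|x\|^p}p+\frac{\|x^*\|^{p'}}{p'} .$$
Put $\kappa_+=\beta$ and $\kappa_-=\hbar$.

**Proposition 4.** *There are functions $\Phi_\pm$ dominating $B_\pm$ with $\Phi_\pm\le\frac12\kappa_\pm V$.*

*Proof.* Consider finite martingales $z_n=(f_n,g_n)$, $0\le n\le N$, on the uniform four-branch tree, with $z_0$ constant. We require the increments along the four branches at each node to be $u_n,-u_n,v_n,-v_n$, where $u_n,v_n\in Z$ depend on the node. We claim that
$$\mathbb E\sum_{n=1}^N|B_\pm(u_n,v_n)|\le2\kappa_\pm\,\mathbb EV(z_N).\tag{14}$$
Replacing $v_n$ by $-v_n$ at a node only relabels two subtrees. So for the form under consideration we may assume $B_\pm(u_n,v_n)\ge0$ everywhere. By Young's inequality, it suffices to bound the left side of (14) by $2\kappa_\pm\|f_N\|_p\|g_N\|_{p'}$.

*The symmetric form.* Realize the $n$th increment as $\varepsilon_na_n+\varepsilon_n'b_n$, where the signs are independent and
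$$a_n=\tfrac12(u_n+v_n),\qquad b_n=\tfrac12(u_n-v_n).$$
Reveal $\varepsilon_n$ and $\varepsilon_n'$ one after the other. The $X$-component $\tilde f$ of $\sum_n(\varepsilon_na_n-\varepsilon_n'b_n)$ is a transform of $f_N-f_0$ by alternating signs. Hence $\|\tilde f\|_p\le2\beta\|f_N\|_p$. Orthogonality of martingale differences gives
$$\mathbb E\langle\tilde f,g_N\rangle=\mathbb E\sum_n\big(B_+(a_n,a_n)-B_+(b_n,b_n)\big)=\mathbb E\sum_nB_+(u_n,v_n).$$
This proves (14) for $B_+$.

*The antisymmetric form.* We use Bourgain's transference [Bo]; a related computation appears in [DP]. Let $H_n$ be the Hilbert transform in the $n$th variable of $\mathbb T^N$. Suppose that $\phi_0$ is constant, and that each $\phi_n(\theta_1,\dots,\theta_n)$ is bounded, takes values in a finite-dimensional subspace of $X$, and has mean zero in $\theta_n$. Then
$$\Big\|\sum_{n=1}^NH_n\phi_n\Big\|_p\le\hbar\Big\|\sum_{n=0}^N\phi_n\Big\|_p.\tag{15}$$

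Indeed, by approximation we may take the $\phi_n$ to be trigonometric polynomials. Choose positive integers $A=(A_1,\dots,A_N)$ increasing so fast that $\operatorname{sgn}(k\cdot A)=\operatorname{sgn}k_n$ for every frequency $k$ of $\phi_n$. For fixed $\theta$, the Hilbert transform of $t\mapsto\sum_{n\ge0}\phi_n(\theta+tA)$ is $\sum_{n\ge1}(H_n\phi_n)(\theta+tA)$. Apply the one-variable inequality and integrate its $p$th power in $\theta$. This gives (15).

Let $\mathsf c$ be the function on $\mathbb T$ equal to $1$ on $(-\frac\pi4,\frac\pi4)$, to $-1$ on $(\frac{3\pi}4,\frac{5\pi}4)$, and to $0$ elsewhere. Let $\mathsf s(\theta)=\mathsf c(\theta-\frac\pi2)$. Realize the $n$th increment as $u_n\mathsf c(\theta_n)+v_n\mathsf s(\theta_n)$. We have
$$\mathsf c(\theta)=\sum_{k\ge1\text{ odd}}\frac{4\sin(k\pi/4)}{\pi k}\cos k\theta .$$
With normalized measure on $\mathbb T$, it follows that
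$$\gamma:=\int_{\mathbb T}(H\mathsf c)\,\mathsf s=\frac4{\pi^2}\sum_{i\ge0}\frac{(-1)^i}{(2i+1)^2}>\frac{32}{9\pi^2}>\frac13 .$$
Since $H$ is antisymmetric, $\int(H\mathsf s)\mathsf c=-\gamma$ and $\int(H\mathsf c)\mathsf c=\int(H\mathsf s)\mathsf s=0$. Therefore (15) gives
$$2\gamma\,\mathbb E\sum_nB_-(u_n,v_n)=\mathbb E\Big\langle\sum_nH_n(f_n-f_{n-1}),\,g_N\Big\rangle\le\hbar\|f_N\|_p\|g_N\|_{p'}.$$
This proves (14) for $B_-$.

*The functions.* Following Burkholder's method, define
$$\Phi_\pm(a)=\frac14\inf\mathbb E\Big(2\kappa_\pm V(z_N)-\sum_n|B_\pm(u_n,v_n)|\Big),$$
where the infimum is over all the martingales above with $z_0=a$. By (14), $\Phi_\pm\ge0$. The constant martingale gives $\Phi_\pm\le\frac12\kappa_\pm V$, and so $\Phi_\pm(0)=0$.

Take almost minimizing martingales starting at the four points $a\pm u$, $a\pm v$. Pad them with zero increments to equal length, and join them by a first step from $a$. This gives
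$$4\Phi_\pm(a)\le\Phi_\pm(a+u)+\Phi_\pm(a-u)+\Phi_\pm(a+v)+\Phi_\pm(a-v)-|B_\pm(u,v)|,$$
which is (1). Taking $v=0$ shows that $\Phi_\pm$ is midpoint convex. Being locally bounded, it is convex. ∎

**Proof of Theorem A.** First let the scalars be real. Take $f\in C_c(\mathbb R^d)\otimes X$ and $g\in C_c(\mathbb R^d)\otimes X^*$ with $\|f\|_p=\|g\|_{p'}=1$. The function $z=(f,g)$ takes values in a finite-dimensional subspace of $Z$, and
$$\int B_\pm(Tz,z)=\langle T_\pm f,g\rangle,\qquad\int V(z)=1.$$
Restrict $\Phi_\pm$ to that subspace and apply Theorem B. We get
$$|\langle T_\pm f,g\rangle|\lesssim[T]\,\kappa_\pm.$$
Such functions $g$ are norming, and $C_c(\mathbb R^d)\otimes X$ is dense in $L^p(\mathbb R^d;X)$. This proves the real case.

For complex scalars, write $T=T_1+iT_2$ with real operators $T_1,T_2$. They satisfy $[T_1],[T_2]\le[T]$. Apply the real case to each, regarding $X$ as a real space. This changes neither $\beta$ nor $\hbar$. ∎

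### Dyadic shifts

The same functions improve the known bounds for dyadic shifts. For a dyadic cube $Q$ of side $2^{-j}$, put $\Delta_Q^k=1_Q(E_{j+k}-E_j)$, where $E_j$ averages over dyadic cubes of side $2^{-j}$. As in [T], a shift of complexity $k$ is given by a finite sum
$$\langle Sf,g\rangle=\sum_Q\frac1{|Q|}\iint_{Q\times Q}a_Q(x,y)\,\langle\Delta_Q^kf(y),\Delta_Q^kg(x)\rangle\,dx\,dy,\qquad-1\le a_Q\le1.$$
For the usual shifts of complexity $k$, the previous bounds were $O(k\beta^2)$ [HH] and, in the symmetric case on the line, $O(k2^{k/2}\beta)$ [PS]. The trade-off between them is discussed in [HH]. The next bound removes it.

**Corollary 5.** *On $L^p(\mathbb R^d;X)$, we have $\|S_+\|\le12k\beta$ and $\|S_-\|\le12k\hbar$.*

*Proof.* Take $z=(f,g)$ as in the proof of Theorem A. The contribution of $Q$ to $\langle S_\pm f,g\rangle$ is
$$\frac1{|Q|}\iint_{Q\times Q}a_Q(x,y)B_\pm\big(\Delta_Q^kz(y),\Delta_Q^kz(x)\big)\,dx\,dy.$$
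Apply Lemma 1 with $D=(\Phi_\pm)_{\langle z\rangle_Q}$. It bounds the absolute value of this contribution by
$$24\int_Q\big(\Phi_\pm(E_{j+k}z)-\Phi_\pm(E_jz)\big).$$
These quantities are nonnegative. By telescoping, their sum is at most $24k\int\Phi_\pm(z)\le12k\kappa_\pm$. ∎

## 5. Sharpness

**The dependence on $X$.** Let $R_1,\dots,R_d$ be the Riesz transforms. By [GMS, Theorem 1.1], the operator $R_1^2-R_2^2$ has norm exactly $\beta$ on $L^p(\mathbb R^2;X)$.

Linear changes of variable preserve multiplier norms, and bounded almost-everywhere limits do not increase them. Scaling the extra frequency variables to zero therefore gives, on $L^p(\mathbb R^d;X)$ with $d\ge2$,
$$\|R_1^2-R_2^2\|\ge\beta,\qquad\|R_1\|\ge\hbar .$$
The first operator is symmetric and the second is antisymmetric. Together with Theorem A, this proves that for every $d\ge2$, every $1<p<\infty$ and every UMD space $X$,
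$$\sup_{\substack{[T]\le1\\T=T^t}}\|T\|\approx\beta_{p,X},\qquad\sup_{\substack{[T]\le1\\T=-T^t}}\|T\|\approx\hbar_{p,X},\qquad\sup_{[T]\le1}\|T\|\approx\beta_{p,X}+\hbar_{p,X}.$$

**The Dini condition.** Let $\omega$ be nondecreasing and subadditive, with $\omega(1)=1$ and $\int_0^1\omega(t)\,dt/t=\infty$. We show that no bound in terms of $\tau$, $C_K$ and this modulus is possible, even on scalar $L^2(\mathbb R)$.

For $R>4$, let $\chi_R$ equal $1$ on $[4,R]$, vanish outside $[2,2R]$, and interpolate linearly in between. Let $T_R$ be convolution with
$$k_R(x)=\rho_R(x)\cos x,\qquad\rho_R(x)=\chi_R(|x|)\,\frac{\omega(1/|x|)}{|x|}.$$
Clearly $|k_R(x)|\le1/|x|$.

Subadditivity gives $s\,\omega(t)\le2\omega(st)$ for $0<s,t\le1$. Suppose that $|h|\le|x|/2$ and that $x$ or $x+h$ lies in the support of $k_R$. Then $|x|,|x+h|\ge1$, and so
$$|\omega(1/|x+h|)-\omega(1/|x|)|\le\omega(|h|/|x|).$$
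It follows that, uniformly in $R$,
$$|x|\,|k_R(x+h)-k_R(x)|\lesssim\frac{|h|}{|x|}+\omega\Big(\frac{|h|}{|x|}\Big)+\min(1,|h|)\,\omega\Big(\frac1{|x|}\Big)\lesssim\omega\Big(\frac{|h|}{|x|}\Big).$$

The functions $\rho_R$ have uniformly bounded variation. Integration by parts shows that the integrals of $k_R$ over intervals are uniformly bounded, and hence so are the testing constants $\tau$ of $T_R$. On the other hand,
$$\|T_R\|_{L^2\to L^2}\ge\int k_R(x)\cos x\,dx\ge2\int_4^R\omega(1/x)\cos^2x\,\frac{dx}x\longrightarrow\infty .$$
Thus the Dini condition is the exact threshold for an estimate in terms of the testing and kernel constants.
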